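\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Id}{Id}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{col}{Corollary}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Suppression of blow-up by a fixed perturbation]
{Suppression of blow-up for the 3-D Navier-Stokes system by a fixed
perturbation of the initial data}
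\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a strong and short-lived shear flow acts on a large, slowly
varying perturbation as a linear Fourier multiplier, and that a suitable
succession of such flows acts as an arbitrarily strong viscosity. We deduce
that, for any compact set $K$ of divergence free vector fields with uniformly
bounded frequencies, there is a single smooth compactly supported field $v$
such that $u_0+v$ generates a global smooth solution of the unforced 3-D
Navier-Stokes system for every $u_0$ in $K$. Nothing is assumed on the size of
the elements of $K$ or on the solutions they generate. The field $v$ can be
chosen below a universal constant in ${\rm BMO}^{-1}$ and arbitrarily small in
$\dot B^{-1}_{\infty,\infty}$.
\end{abstract}
\maketitle

\section{Introduction}

Given a divergence free vector field $W$, we consider the system
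$$
{\rm (NS)}_W\qquad
\left\{\begin{array}{l}
\partial_tu+\dive(u\otimes u+W\otimes u+u\otimes W)-\Delta u=-\nabla p,
\qquad (t,x)\in\R^+\times\R^3,\\
\dive u=0,\\
u|_{t=0}=u_0.
\end{array}\right.
$$
For $W=0$ this is the incompressible Navier-Stokes system, which we call
(NS3D). If $W$ solves (NS3D), then $u$ solves ${\rm (NS)}_W$ exactly when
$W+u$ solves (NS3D). We shall mostly deal with the exact solutions
\begin{equation}\label{shear}
W_N(t,x)=\alpha N^2e^{-N^2t}\sin(Nk\cdot x)\,e,
\end{equation}
where $e$ and $k$ are orthogonal unit vectors, $\alpha>0$ is fixed and $N$ is
large. At the scale of $W_N$, a fixed field $u_0$ varies slowly, with
parameter $\e=1/N$, while the Reynolds number of $W_N$ is $\alpha/\e$. This is
the ill-prepared scaling of \cite{cgp}.

Our interest in this system comes from the geometry of the set $\cG$ of
initial data which generate global smooth solutions of (NS3D). Let
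$L^3_\sigma$ be the space of divergence free fields in $L^3(\R^3)$. We define
$\cG$ as the set of $u_0$ in $L^3_\sigma$ for which (NS3D) has a mild solution
in $L^5(\R^+\times\R^3)$. Such a solution is smooth for positive time. If
$u_0$ also belongs to $H^1$, then by Serrin's criterion it is the unique global
strong solution.

The set $\cG$ is open and connected \cite{gip}, and it contains the data which
are small in ${\rm BMO}^{-1}$ \cite{kt}. It also contains large data which
vary slowly in one direction, see \cite{cg,cgp,cz}. Chemin, Gallagher and
Zhang proved in \cite{cgz} that suitable data of this type may be added to an
element of $\cG$ without leaving $\cG$. Hence $\cG$ contains arbitrarily long
segments through each of its points. In these results the direction in which
the data are large has a special structure, and the datum which is perturbed
is known beforehand to be in $\cG$.

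We ask whether an added flow can also \emph{produce} global regularity.
\begin{quote}
Given a large set $K$ of arbitrary data, is there one field $v$ of finite
energy such that $K+v$ is contained in $\cG$?
\end{quote}
For a single datum, $v=-u_0$ will do. The difficulty is that $v$ must not
depend on the element of $K$. The question gains interest from the recent
constructions of singularities with a smooth force. We refer to \cite{leiren},
which also reports an announcement of unforced blow-up. None of these
constructions is used here.

Positive answers are known when the equations or the class of data are
modified. A fast rotation regularizes all the data in a given ball
\cite{bmn,cdgg}, and so does a suitable transport noise, with high probability
\cite{fl}. The rotation can be put in the initial data \cite{mn}, but in the
whole space this requires a velocity which grows at infinity. We do not know of
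an earlier result of this kind for (NS3D) in $\R^3$ with finite energy.

\medbreak
Let $\cB_\Lambda$ be the space of real divergence free fields in $L^2(\R^3)$
whose Fourier transform is supported in $\{|\xi|\leq\Lambda\}$, endowed with
the $L^2$ norm. It is continuously embedded in $L^3$ and in every $H^s$. We
write $\PP$ for the Leray projector. Our first result describes what $W_N$
leaves of a perturbation once it has died out.

\begin{thm}\label{eddy}
Let $\alpha>0$ and let $(e,k)$ be orthonormal. There are linear maps
$M_{\alpha,e,k}(\xi)$ of the plane $\xi^\perp\subset\mathbb C^3$ with the
following properties. They are continuous in $\xi\neq0$, bounded on bounded
sets and invertible for almost every $\xi$. If $K$ is a bounded subset of some
$\cB_\Lambda$ and $N$ is large enough, then for each $u_0$ in $K$ the system
${\rm (NS)}_{W_N}$ has a bounded mild solution $u$ in $C([0,T_N];L^3)$, where
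$T_N=2N^{-2}\log N$, and
\begin{equation}\label{limit}
\lim_{N\to\infty}\ \sup_{u_0\in K}\
\bigl\|u(T_N)-M_{\alpha,e,k}(D)u_0\bigr\|_{L^3}=0.
\end{equation}
Moreover, as $\alpha$ tends to $0$,
\begin{equation}\label{expansion}
M_{\alpha,e,k}(D)a=a+\frac{\alpha^2}8\,\PP\Bigl(\partial_e^2a
-2\,\partial_e^2(a\cdot k)\,k-4\,\partial_e\partial_k(a\cdot k)\,e\Bigr)
+O(\alpha^3),
\end{equation}
in the sense of symbols, uniformly for $0<|\xi|\leq\Lambda$.
\end{thm}

\begin{rmk}
The limit \eqref{limit} is linear although $u_0$ is large, and no relation is
required between $\alpha$, $\Lambda$ and the size of $K$. The term of order
$\alpha^2$ in \eqref{expansion} is an eddy viscosity. For steady flows and
infinitesimal perturbations this notion is classical \cite{ms,df}. As in
\cite{ms}, it is negative for some perturbations. However, its sum over the
six ordered pairs of coordinate axes is dissipative.
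\end{rmk}

In the second section we collect some stability properties of $\cG$, and we
show how to replace $W_N$ by a field which decays at infinity. In the third
section we write ${\rm (NS)}_{W_N}$ in coordinates which follow the low
frequencies of the solution, and we prove that it is then close to a linear
system. These coordinates are borrowed from Lagrangian-mean theories
\cite{am,gv}. The estimates use a decreasing radius of analyticity, as in
\cite{chemin,cgp}. The linear system is analysed in the fourth section, where
Theorem~\ref{eddy} is proved.

In the fifth section we deduce the main result of this paper.

\begin{thm}\label{main}
There is a universal constant $C_\star$ with the following property. Let
$\Lambda$ and $\eta$ be positive, let $K$ be a compact subset of $\cB_\Lambda$
and let $u_\star$ be in $L^3_\sigma$. Then there is a divergence free field $v$
in $C^\infty_c(\R^3)$ such that
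$$
u_\star+u_0+v\in\cG\quad\hbox{for every }u_0\in K,
$$
and
$$
\|v\|_{{\rm BMO}^{-1}}\leq C_\star,\qquad
\|v\|_{\dot B^{-1}_{\infty,\infty}}\leq\eta .
$$
\end{thm}

For example, $K$ may be a closed ball of any radius in any finite dimensional
subspace of $\cB_\Lambda$. It may also be the infinite dimensional set of all
$u_0$ in $\cB_\Lambda$ with $\|\langle x\rangle u_0\|_{L^2}\leq R$, for any $R$.
Thus $\cG$ contains arbitrarily large balls in prescribed directions, and their
centres can be found within a universal ${\rm BMO}^{-1}$ distance of any given
field.

A compact subset of $\dot H^{\frac12}$ is uniformly approximated by its
projections on the annuli $\{\Lambda^{-1}\leq|\xi|\leq\Lambda\}$. Hence we
also get the following statement.

\begin{col}
Let $K$ be a compact set of divergence free fields in $\dot H^{\frac12}(\R^3)$
and let $\eta>0$. There is a divergence free field $v$ in $C_c^\infty(\R^3)$
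such that every point of $K+v$ lies within distance $\eta$ of $\cG$ in
$\dot H^{\frac12}$.
\end{col}

The field $v$ is built from finitely many shear flows with widely separated
frequencies. They act one after the other, starting from the highest
frequency, and together they damp all the elements of $K$. The shear flows
which act later belong to the initial data of those which act earlier. This is
why we need Theorem~\ref{eddy} without any smallness condition.

\begin{rmk}
The bounds on $v$ come from a separate argument whose ideas are known. They are
the transfer from high to low frequencies of Bourgain and Pavlovi\'c \cite{bp},
used with a prescribed stress as in \cite{cp}, and the repeated squaring of
Palasek \cite{palasek}. In particular, the case $K=\{0\}$ is close to an
extension anticipated in \cite{palasek}. That mechanism only translates $K$.
The new point is to contract it.
\end{rmk}

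\begin{rmk}
We answer the above question only for data with bounded frequencies, and for a
neighbourhood of $K$ in $L^3$ which we do not quantify. We do not prove that
$\cG$ contains arbitrarily large balls of $H^1$. The obstacle is that shear
flows are unstable, so that our estimates lose a factor which is exponential in
the frequency of $u_0$.
\end{rmk}

\section{Stability of global solutions and wave packets}

Let us set $Y=L^5(\R^+\times\R^3)$, $Z=L^2(\R^+;L^\infty)$ and
$$
B(u,v)(t)=-\frac12\int_0^te^{(t-t')\Delta}\,
\PP\dive(u\otimes v+v\otimes u)(t')\,dt'.
$$
We recall that $\|e^{t\Delta}a\|_Y\leq C\|a\|_{L^3}$. The operator
$e^{t\Delta}\PP\dive$ has norm $Ct^{-\frac45}$ from $L^{\frac52}$ to $L^5$, and
norm $Ct^{-\frac12}$ on $L^5$. The Hardy-Littlewood-Sobolev inequality in time
therefore gives
\begin{equation}\label{bilinear}
\begin{split}
\|B(u,v)\|_Y&\leq C\|u\|_Y\|v\|_Y,\\
\|B(V,u)\|_Y&\leq C\|V\otimes u\|_{L^{\frac{10}7}(\R^+;L^5)}
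\leq C\|V\|_Z\|u\|_Y.
\end{split}
\end{equation}
For $V$ in $Z$, let $\cG_V$ be the set of $a$ in $L^3_\sigma$ for which
\begin{equation}\label{mild}
u=e^{t\Delta}a+B(u,u)+2B(V,u)
\end{equation}
has a solution in $Y$. This is the mild form of ${\rm (NS)}_V$, and
$\cG_0=\cG$.

\begin{lem}\label{stability}
Let $V$ be in $Z$ and let $K$ be a compact subset of $\cG_V$. Let $(V_n)$ be a
bounded sequence in $Z$ such that $B(V_n-V,u)$ tends to $0$ in $Y$ for each $u$
in $Y$. Let $(f_n)$ tend to $0$ in $Y$. Then there is $\delta>0$ such that, for
$n$ large and for every $a'$ in $L^3_\sigma$ within distance $\delta$ of $K$,
the equation
$$
u'=e^{t\Delta}a'+f_n+B(u',u')+2B(V_n,u')
$$
has a solution in $Y$.
\end{lem}

\begin{proof}
By compactness it is enough to treat the case $K=\{a\}$. Let $u$ solve
\eqref{mild}, and let us write $u'=u+d$ and $L_nd=2B(u+V_n,d)$. The equation
becomes
\begin{equation}\label{diff}
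(\Id-L_n)d=e^{t\Delta}(a'-a)+f_n+2B(V_n-V,u)+B(d,d).
\end{equation}
We split $\R^+$ into consecutive intervals on which the norms of $u$ in $Y$ and
of $V_n$ in $Z$ are small. Their number is bounded independently of $n$. With
respect to this splitting, $L_n$ is block triangular. By \eqref{bilinear} it is
uniformly bounded and its diagonal blocks have norm at most $1/2$. So
$\Id-L_n$ has a uniformly bounded inverse on $Y$. The first three terms on the
right of \eqref{diff} are small, and the contraction principle applies.
\end{proof}

In particular $\cG$ is open, and it contains a ball centred at $0$.

Let $\chi$ be a real Schwartz function whose Fourier transform is supported in
a ball $\{|\xi|\leq R\}$, and let $(e,k)$ be orthonormal. We define
\begin{equation}\label{packet}
\phi_\lambda=-\PP\dive\bigl(\chi\cos(\lambda k\cdot x)
(e\otimes k+k\otimes e)\bigr)
\quad\hbox{and}\quad
r=\frac14\,\PP\dive(\chi^2e\otimes e).
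\end{equation}

\begin{lem}\label{packets}
For $\lambda$ large, $H_\lambda=e^{t\Delta}\phi_\lambda$ satisfies
$|H_\lambda(t,x)|\leq C\lambda e^{-\lambda^2t/2}$. As $\lambda$ tends to
infinity,
\begin{gather}
\lambda^{-1}H_\lambda(\lambda^{-2}t,\lambda^{-1}x)\longrightarrow
\chi(0)e^{-t}\sin(k\cdot x)\,e\quad\hbox{pointwise},\label{local}\\
f_\lambda:=e^{t\Delta}r+B(H_\lambda,H_\lambda)\longrightarrow0
\quad\hbox{in }Y.\label{stress}
\end{gather}
\end{lem}

\begin{proof}
The Fourier transform of $\phi_\lambda$ is supported in the two balls of radius
$R$ centred at $\pm\lambda k$, where
\begin{equation}\label{symbol}
\wh\phi_\lambda(\pm\lambda k+\xi)=\pm\frac\lambda{2i}\,\wh\chi(\xi)\,e+O(1).
\end{equation}
This gives the bound on $H_\lambda$ and \eqref{local}.

Since $e\cdot k=0$, we have $\wh\phi_\lambda(\xi)\cdot\xi'=O(\lambda)$ for
$\xi$ and $\xi'$ in these balls. Thus the Fourier transform of
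$\PP(H_\lambda\cdot\nabla H_\lambda)$ is bounded by
$C\lambda^2e^{-\lambda^2t}$. It is supported in the three balls of radius $2R$
centred at $0$ and $\pm2\lambda k$.

On the last two balls, the Fourier transform of $B(H_\lambda,H_\lambda)$ is
bounded by $C\lambda^2te^{-\lambda^2t}$. On the first one it is bounded by
$Ce^{-t|\xi|^2}$, and for $t>0$ it converges to $-e^{-t|\xi|^2}\wh r(\xi)$. This
limit follows from \eqref{symbol}, since the mean of $\sin^2$ is $1/2$ and
$\int_0^\infty\lambda^2e^{-2\lambda^2t}dt=1/2$. By dominated convergence,
$\wh f_\lambda$ tends to $0$ in $L^5(\R^+;L^{\frac54})$. The Hausdorff-Young
inequality gives \eqref{stress}.
\end{proof}

\begin{col}\label{twouses}
Let $K$ be a compact subset of $L^3_\sigma$.

{\rm (i)} If $K\subset\cG$, then $K+r+\phi_\lambda\subset\cG$ for $\lambda$
large.

{\rm (ii)} If $K\subset\cG_{W_N}$ for some flow of the form \eqref{shear}, then
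$K+v\subset\cG$ for some $v$ in $L^3_\sigma$.
\end{col}

\begin{proof}
The field $H_\lambda$ belongs to $Y$, and $H_\lambda+u$ solves (NS3D) with
datum $a+r+\phi_\lambda$ if and only if
\begin{equation}\label{withpacket}
u=e^{t\Delta}a+f_\lambda+B(u,u)+2B(H_\lambda,u).
\end{equation}
The family $(H_\lambda)$ is bounded in $Z$, and tends to $0$ in
$L^2([t_0,\infty[;L^\infty)$ for each $t_0>0$. As the norm of a fixed $u$ in
$L^5([0,t_0]\times\R^3)$ tends to $0$ with $t_0$, \eqref{bilinear} shows that
$B(H_\lambda,u)$ tends to $0$ in $Y$. So (i) follows from Lemma~\ref{stability}
with $V=0$.

For (ii), we choose $\chi$ with $\chi(0)=\alpha N$. We apply to $H_\lambda$,
$f_\lambda$, $r$ and $\phi_\lambda$ the scaling
$F(t,x)\mapsto\ell F(\ell^2t,\ell x)$ with $\ell=N/\lambda$, where $N$ is fixed.
It preserves the norms of $Y$ and $Z$ and the form of \eqref{withpacket}. The
rescaled fields $H_\lambda^\ell$ are bounded by $CNe^{-N^2t/2}$, and they
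converge pointwise to $W_N$ by \eqref{local}. By \eqref{bilinear} and dominated
convergence, $B(H^\ell_\lambda-W_N,u)$ tends to $0$ in $Y$ for each $u$ in $Y$.
We apply Lemma~\ref{stability} with $V=W_N$, and we take for $v$ the rescaled
field $r+\phi_\lambda$, with $\lambda$ large.
\end{proof}

\section{The system in the frame of the mean flow}

By invariance under orthogonal maps, we may assume that $e=e_1$ and $k=e_3$. We
write $W=W_N$ and
$$
\e=\frac1N,\qquad s=N^2t,\qquad S=2\log N,
$$
$$
w=\alpha e^{-s}\sin(Ny_3),\qquad w'=\alpha e^{-s}\cos(Ny_3),
$$
so that $W=N^2we_1$. The term $u^3\partial_3W$ of ${\rm (NS)}_W$ creates an
oscillation of size $N$. This oscillation only expresses that the shear flow is
displaced by the low frequencies of $u$, and we remove it by a change of
variables.

Let $J$ be the Fourier projector on $\{|\xi|\leq N/2\}$. For a divergence free
field $z(t,y)$, we set $\beta=Jz$, $\wt z=z-\beta$ and $b=W+z$. Let $X$ solve
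$$
\partial_tX=\beta\cdot\nabla X,\qquad X(0,y)=y.
$$
The map $X(t,\cdot)$ is the inverse of the flow of $-\beta$, so it is a volume
preserving diffeomorphism. With the convention
$(\nabla X)_{ij}=\partial_jX^i$, we set $F=\nabla X$ and $g=F^TF$. Then
$\det F=1$ and
\begin{equation}\label{metric}
\partial_tF=\beta\cdot\nabla F+F\nabla\beta,\qquad
\partial_tg=\beta\cdot\nabla g+g\nabla\beta+(\nabla\beta)^Tg.
\end{equation}

We look for a solution $U$ of (NS3D) defined by $U\circ X=Fb$. This field is
divergence free, and its pull-back as a $1$-form is $gb$. We pull back in the
same way each term of $\partial_tU-U\times\curl U+\curl\curl U$. By Cartan's
formula, the first one gives $\partial_t(gb)+\beta\times\curl(gb)$ up to a
gradient. The second one gives $-b\times\curl(gb)$, and the third one gives
$g\curl(g\curl(gb))$. Hence $U$ solves (NS3D) as soon as
\begin{equation}\label{pulled}
\partial_t(gb)-(W+\wt z)\times\curl(gb)+g\curl\bigl(g\curl(gb)\bigr)\equiv0,
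\end{equation}
where $\equiv$ denotes equality up to a gradient.

Let us write $g=\Id+\e^2h$ and $\mu=\PP(gb-W)$, so that $gb\equiv W+\mu$ and
$\mu\equiv z+whe_1+\e^2hz$. We have $W\times\curl W\equiv0$ and
$\partial_tW=-\curl\curl W=-N^4we_1$, while $\curl W=N^3w'e_2$. The identity
$a\times\curl c=(\nabla c)^Ta-a\cdot\nabla c$ gives
\begin{align*}
we_1\times\curl z+\wt z\times\curl(we_1)
&\equiv w(\nabla\beta^1-\partial_1z)-N\wt z^{\,3}w'e_1,\\
we_1\times\curl(whe_1)&\equiv
w^2\bigl(\tfrac12\nabla h_{11}-\partial_1he_1\bigr).
\end{align*}
Consequently \eqref{metric} and \eqref{pulled} reduce to the system
\begin{equation}\label{system}
\left\{\begin{array}{l}
\partial_s\mu-\e^2\Delta\mu=\PP\bigl(\cL(z,h)+\cN\bigr),\\[2pt]
\partial_sh=\nabla\beta+(\nabla\beta)^T
+\e^2\bigl(\beta\cdot\nabla h+h\nabla\beta+(\nabla\beta)^Th\bigr),\\[2pt]
z=\mu-\PP(whe_1)-\e^2\PP(hz),\qquad\beta=Jz,\\[2pt]
\mu|_{s=0}=u_0,\qquad h|_{s=0}=0,
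\end{array}\right.
\end{equation}
where
\begin{align*}
\cL(z,h)={}&w(\nabla\beta^1-\partial_1z)-N\wt z^{\,3}w'e_1
+w^2\bigl(\tfrac12\nabla h_{11}-\partial_1he_1\bigr)\\
&-whe_1-\e\curl(w'he_2),\\
\cN={}&\e^2we_1\times\curl(hz)+\e^2\wt z\times\curl\mu
-\e^3h\curl(w'he_2)\\
&-\e^2\bigl(g\curl(g\curl\mu)-\curl\curl\mu\bigr).
\end{align*}
The \emph{linear system} is obtained from \eqref{system} by dropping $\cN$ and
the terms with the factor $\e^2$ in the second and third lines.

We denote by $E$ the space $L^1\cap L^{\frac32}(\R^3_\xi)$. It is a convolution
algebra, and $\|f\|_{L^3\cap L^\infty}\leq C\|\wh f\|_E$.

\begin{lem}\label{nonlinear}
Let $K$ be a bounded subset of $\cB_\Lambda$. For $N$ large and $u_0$ in $K$,
the system \eqref{system} and the linear system have solutions $(\mu,h,z)$ and
$(\mu_{\rm lin},h_{\rm lin},z_{\rm lin})$ on $[0,S]$ such that
$$
\|\wh z(s)\|_E+\|\wh h(s)\|_E\leq CS^3
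\quad\hbox{and}\quad
\|\wh z(s)-\wh z_{\rm lin}(s)\|_E\leq C\e S^p .
$$
Here $p$ is an absolute constant, and $C$ depends only on $\alpha$, $\Lambda$
and $K$. Moreover, $\wh z$ is continuous in time with values in $E$, the field
$h$ is smooth in space, and $|\xi|^2\wh z$ belongs to $L^1([0,S];E)$.
\end{lem}

\begin{proof}
Let $d(\xi)$ be the distance from $\xi$ to $N\Z e_3$. This function is
subadditive and invariant under translation by $Ne_3$. It satisfies
$|(\xi_1,\xi_2)|\leq d(\xi)\leq|\xi|$, and $d(\xi)=|\xi|$ if $|\xi|\leq N/2$. If
$z$ is divergence free, then $|\wh z^{\,3}|\leq|(\xi_1,\xi_2)|\,|\wh z|/|\xi|$.
Hence
\begin{equation}\label{liftup}
N|\wh z^{\,3}(\xi)|\leq2d(\xi)|\wh z(\xi)|\qquad\hbox{if }|\xi|>N/2.
\end{equation}
For a constant $\kappa\geq1$ to be chosen, we set $\varpi(s)=(1+s)^{-2}$ and
$$
\Phi(s,\xi)=\kappa\,\frac{1+d(\xi)}{1+s},\qquad
\Psi(s,\xi)=\kappa\,\frac{1+|\xi|}{1+s}+\e|\xi|,
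$$
$$
[f]_q=\bigl\|\,\|e^\Phi\wh f\|_{L^q([0,S])}\bigr\|_E,\qquad
[f]^*_q=\bigl\|\,\|e^\Psi\wh f\|_{L^q([0,S])}\bigr\|_E .
$$
The following facts hold with constants independent of $N$ and $\kappa$.
\begin{itemize}
\item[(a)] As both phases are subadditive,
$[f_1f_2]_q\leq C[f_1]_\infty[f_2]_q$, and the same holds for the starred
norms.
\item[(b)] Multiplication by $e^{\pm iNy_3}$ preserves $[\,\cdot\,]_q$ and
commutes with $d(D)$.
\item[(c)] $[Jf]_q^*\leq2[f]_q$, and $[(\e\nabla)^jf]_q\leq C[f]^*_q$ for
$0\leq j\leq2$.
\end{itemize}
We work with pairs $\cU=(\mu,h)$, where $\mu$ is divergence free and $h$ is
symmetric, and with the norm
$$
\|\cU\|=[\mu]_\infty+\bigl[\bigl(\kappa\varpi(1+d(D))+\e^2|D|^2\bigr)\mu\bigr]_1
+[\varpi h]^*_\infty+\bigl[\kappa\varpi^2(1+|D|)h\bigr]^*_1 .
$$
Suppose that $\partial_s\mu-\e^2\Delta\mu=G$ and $\partial_sh=G'$, with the
initial data of \eqref{system}. For each $\xi$, we integrate the differential
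inequalities satisfied by $e^\Phi|\wh\mu|$ and $\varpi e^\Psi|\wh h|$. This
gives
\begin{equation}\label{duhamel}
\|\cU\|\leq2e^{\kappa(1+\Lambda)}\|\wh u_0\|_E+2[G]_1+2[\varpi G']_1^* .
\end{equation}

\smallskip
\noindent\emph{The linear terms.} Let $z^\flat=\mu-\PP(whe_1)$. Since
$e^{-s}\leq C\varpi^2$, we infer from (b), (c) and \eqref{liftup} that
$$
[\varpi(1+d(D))z^\flat]_1\leq C\kappa^{-1}\|\cU\|
$$
and that, for any divergence free $z$,
\begin{equation}\label{linest}
[\cL(z,h)]_1+[\varpi\nabla Jz]^*_1
\leq C[\varpi(1+d(D))z]_1+C[\varpi^2(1+|D|)h]^*_1 .
\end{equation}
Here $C$ depends only on $\alpha$. By \eqref{duhamel}, the linear system reads
$\cU=\cU_0+\mathcal A\,\cU$ with $\|\mathcal A\|\leq C\kappa^{-1}$. We fix
$\kappa$ so that $\|\mathcal A\|\leq1/2$. Then we fix $R$, depending only on
$\alpha$, $\Lambda$ and $K$, so that $\|\cU_0\|\leq R/4$. The linear system has
a unique solution, and $\|\cU_{\rm lin}\|\leq R/2$.

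\smallskip
\noindent\emph{The nonlinear terms.} Let $\|\cU\|\leq R$. From now on the
constants may depend on $R$. The norm $\tn f=[f]_\infty+[\e^2|D|^2f]_1$
satisfies
$$
\tn{f_1f_2}\leq C\tn{f_1}\,\tn{f_2}\quad\hbox{and}\quad
[(1+\e|D|)^2f]_1\leq CS\tn f .
$$
We have $\tn\mu\leq R$ and $[h]^*_\infty\leq CS^2$. By (b) and (c), it follows
that $\tn h+\tn{wh}\leq CS^3$. For $N$ large, the third line of \eqref{system}
is therefore solved by a Neumann series, and
$$
\tn z\leq CS^3,\qquad\tn{z-z^\flat}\leq C\e^2S^6 .
$$
As $1+d(\xi)\leq N(1+\e|\xi|)$, Inequality \eqref{linest} gives
$$
[\cL(z-z^\flat,0)]_1+[\varpi\nabla J(z-z^\flat)]_1^*\leq C\e S^7 .
$$

The first two terms of $\cN$ are $\e\,we_1\times\e\curl(hz)$ and
$\e\,\wt z\times\e\curl\mu$. By (a) and (b), their $[\,\cdot\,]_1$ norms are at
most $C\e S^7$. The third term is $-\e^2h\,\e\curl(w'he_2)$, and its norm is at
most $C\e^2S^5$. The last term is a sum of products, each with a coefficient
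$\e^2$ or $\e^4$. Such a product has one factor $\e\nabla\mu$ or
$\e^2\nabla^2\mu$, which we estimate in $[\,\cdot\,]_1$. It also has one or two
factors $h$ or $\e\nabla h$, which we estimate in $[\,\cdot\,]_\infty$ by (c).
So its norm is at most $C\e^2S^5$.

In the equation for $h$, we have $[\beta]^*_\infty\leq CS^3$ and
$[\nabla\beta]^*_1\leq CNS^4$. Hence
\begin{align*}
\e^2[\varpi\beta\cdot\nabla h]_1^*
&\leq C\e^2[\beta]^*_\infty[\varpi|D|h]_1^*\leq C\e^2S^5,\\
\e^2[\varpi h\nabla\beta]_1^*
&\leq C\e^2[\varpi h]_\infty^*[\nabla\beta]_1^*\leq C\e S^4,
\end{align*}
and $(\nabla\beta)^Th$ is bounded in the same way.

All these estimates are multilinear, so they apply to differences as well. Thus
\eqref{system} reads $\cU=\cU_0+\mathcal A\,\cU+\mathcal Q(\cU)$, where
$\mathcal Q$ has size and Lipschitz constant at most $C\e S^{p'}$ on the ball of
radius $R$, for some absolute $p'$. For $N$ large there is a fixed point in this
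ball, and $\|\cU-\cU_{\rm lin}\|\leq C\e S^{p'}$. The lemma follows, continuity
in time being a consequence of dominated convergence.
\end{proof}

\section{The linear system and the eddy viscosity}

Let $N>4\Lambda$. In the linear system, the spectrum of $h$ stays in the ball
$\{|\xi|\leq\Lambda\}$, and that of $\mu$ stays in the translates of this ball
by $N\Z e_3$. We fix $\xi$ with $0<|\xi|\leq\Lambda$. We view
$\mu_n=\wh\mu(s,\xi+nNe_3)$ as the $n$-th Fourier coefficient of a periodic
function of a variable $\theta$, which we measure in the $\ell^1$ norm of its
coefficients. We do the same for $z$, and we write $h$ for $\wh h(s,\xi)$ and
$a$ for $\wh u_0(\xi)$. From now on $w=\alpha e^{-s}\sin\theta$,
$w'=\partial_\theta w$ and $\nabla=i\xi$.

On the $n$-th mode, $\e^2\Delta$ acts as $-|\e\xi+ne_3|^2$. For $n\neq0$, the
projector $\PP$ acts as $\Pi+O(\e)$, uniformly in $n$, where $\Pi$ is the
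orthogonal projector on $e_3^\perp$. The divergence free condition gives
$Nz_n^3=-\xi\cdot z_n/n$ for $n\neq0$. After this substitution the coefficients
of the system have a limit as $\e$ tends to $0$.

Let us denote the mean in $\theta$ by a bar and the oscillating part by a tilde.
The limit system is
\begin{equation}\label{limsys}
\left\{\begin{array}{l}
\partial_s\beta=\PP\,\overline{\cL_0},\qquad
(\partial_s-\partial_\theta^2)\wt\mu=\Pi\,\wt{\cL_0},\qquad
\partial_sh=\nabla\beta+(\nabla\beta)^T,\\[3pt]
z=\beta+\wt z,\qquad\wt z=\wt\mu-w\,\Pi he_1,\qquad
\partial_\theta\Omega=-\dive\wt z,\qquad\overline\Omega=0,\\[3pt]
(\beta,\wt\mu,h)|_{s=0}=(a,0,0),
\end{array}\right.
\end{equation}
where $\mu=\beta+\wt\mu$, $\PP=\PP(\xi)$ and
$$
\cL_0=w(\nabla\beta^1-\partial_1z)-\Omega w'e_1
+w^2\bigl(\tfrac12\nabla h_{11}-\partial_1he_1\bigr)-whe_1+w\,e_3\times he_2 .
$$

\begin{lem}\label{linear}
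The limit $M_\alpha(\xi)a=\lim_{s\to\infty}\beta(s)$ exists for the solution of
\eqref{limsys}. The maps $M_\alpha(\xi)$ are continuous in $\xi\neq0$, bounded
on bounded sets and invertible for almost every $\xi$. They satisfy
\eqref{expansion} with $(e,k)=(e_1,e_3)$. Moreover, for $u_0$ in $\cB_\Lambda$,
\begin{equation}\label{linlimit}
\|\wh z_{\rm lin}(S)-M_\alpha\wh u_0\|_E\leq C\e\|\wh u_0\|_E .
\end{equation}
\end{lem}

\begin{proof}
Both for $\e=0$ and for $\e>0$, the right-hand side of the equation for $\mu$ is
bounded in $\ell^1$ by $Ce^{-s}(\|\mu\|_{\ell^1}+|h|)$. We also have
$|\partial_sh|\leq C\|\mu\|_{\ell^1}$, and the heat semigroup is a contraction.
Gronwall's lemma gives
$$
\|\mu(s)\|_{\ell^1}\leq C|a|\quad\hbox{and}\quad|h(s)|\leq Cs|a| .
$$
For $\e=0$, we insert these bounds in Duhamel's formula. We find that
$\beta(s)$ converges and that
\begin{equation}\label{decay}
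|\beta(s)-M_\alpha(\xi)a|+\|\wt z(s)\|_{\ell^1}\leq C(1+s)^2e^{-s}|a| .
\end{equation}
The coefficients of the right-hand sides for $\e>0$ and for $\e=0$ differ by
$O(\e e^{-s})$. In addition,
$$
\bigl|e^{-s|\e\xi+ne_3|^2}-e^{-sn^2}\bigr|\leq C\e
\qquad\hbox{for }n\in\Z\hbox{ and }0\leq s\leq S .
$$
By Gronwall's lemma again, the two fields $\mu$ differ by at most $C\e|a|$ in
$\ell^1$ on $[0,S]$, and so do the two fields $z$. Together with \eqref{decay}
at $s=S$, this proves \eqref{linlimit}.

The iteration which solves \eqref{limsys} converges locally uniformly for
complex $\alpha$, uniformly for $0<|\xi|\leq\Lambda$. So $M_\alpha(\xi)$ is
continuous in $\xi\neq0$ and entire in $\alpha$, with $M_0(\xi)=\Id$. Written
for $(\mu,\alpha h)$, the system involves $\alpha$ and $\xi$ only through
$\alpha\xi$ and $\PP(\xi)$. Hence $M_\alpha(\varrho\xi)=M_{\alpha\varrho}(\xi)$
for $\varrho>0$. On each ray, $\det M_\alpha$ is thus an analytic function of
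$|\xi|$ which equals $1$ at the origin. It follows that $M_\alpha(\xi)$ is
invertible almost everywhere.

It remains to compute the Taylor expansion in $\alpha$. Its remainder is uniform
by Cauchy's estimates. We write $a^{\rm h}=\Pi a$ and
$\nabla_{\rm h}=\Pi\nabla$. At order $0$,
$$
\beta=a,\qquad\wt\mu=0,\qquad h=s\bigl(\nabla a+(\nabla a)^T\bigr).
$$
At order $1$, the mean of $\cL_0$ vanishes. Since $h$ has zero trace,
$\Pi(-he_1+e_3\times he_2)=h_{33}e_1$. Therefore
$$
(\partial_s-\partial_\theta^2)\wt\mu
=w\bigl(\nabla_{\rm h}a^1-\partial_1a^{\rm h}+2s\,\partial_3a^3e_1\bigr).
$$
As $(\partial_s-\partial_\theta^2)w=0$, we get, at this order,
$$
\wt\mu=w\bigl(s\nabla_{\rm h}a^1-s\,\partial_1a^{\rm h}
+s^2\partial_3a^3e_1\bigr),\qquad
\wt z=w\bigl(-2s\,\partial_1a^{\rm h}+s^2\partial_3a^3e_1\bigr).
$$
At order $2$, we use that $\overline{\Omega w'}=\overline{w\dive\wt z}$, that
$he_1\equiv s\,\partial_1a$ and that $\overline{w^2}=\alpha^2e^{-2s}/2$. This
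gives
\begin{align*}
\overline{\cL_0}&\equiv-\overline{w\,\partial_1\wt z}
-\overline{w\dive\wt z}\,e_1-\overline{w^2}\,s\,\partial_1^2a\\
&=\frac{\alpha^2}2e^{-2s}\Bigl(s\,\partial_1^2a^{\rm h}-s\,\partial_1^2a^3e_3
-(2s+2s^2)\,\partial_1\partial_3a^3e_1\Bigr).
\end{align*}
Both $se^{-2s}$ and $s^2e^{-2s}$ have integral $1/4$ on $\R^+$. So
$$
M_\alpha a=a+\frac{\alpha^2}8\,\PP\bigl(\partial_1^2a-2\,\partial_1^2a^3e_3
-4\,\partial_1\partial_3a^3e_1\bigr)+O(\alpha^3),
$$
which is \eqref{expansion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eddy}]
We set $M_{\alpha,e_1,e_3}=M_\alpha$. Let $(\mu,h,z)$ be given by
Lemma~\ref{nonlinear}. We define $X$, $F$ and $U$ from $z$ as in the third
section, for $0\leq t\leq T_N=\e^2S$. The matrices $F^TF$ and $\Id+\e^2h$ solve
the same linear transport equation \eqref{metric} with the same initial value,
so they coincide. Thus \eqref{pulled} holds, $U$ solves (NS3D) in the sense of
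distributions, and $|F|\leq2$ for $N$ large.

In $L^3\cap L^\infty$, the norm of $\beta$ is at most $CS^3$ and that of
$\nabla\beta$ is at most $CNS^3$. We use $\partial_tX=F\beta$ and the transport
equation \eqref{metric} for $F$, whose velocity is divergence free. They give,
on $[0,T_N]$,
\begin{equation}\label{displacement}
\|X-\Id\|_{L^3\cap L^\infty}\leq C\e^2S^4\quad\hbox{and}\quad
\|F-\Id\|_{L^3\cap L^\infty}\leq C\e S^4 .
\end{equation}
The field $u=U-W$ satisfies $u|_{t=0}=u_0$ and
\begin{equation}\label{back}
u\circ X=z+(F-\Id)(W+z)+(W-W\circ X).
\end{equation}
So $u$ is bounded and belongs to $C([0,T_N];L^3)$. It is divergence free and
solves ${\rm (NS)}_W$ in the sense of distributions. Since a harmonic function
in $L^3$ vanishes, it is a mild solution.

At time $T_N$ we have $|W|\leq\alpha$ and $|\nabla W|\leq\alpha N$. By
\eqref{displacement}, the last two terms of \eqref{back} then tend to $0$ in
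$L^3$. Let $u_1=M_\alpha(D)u_0$. By Lemmas~\ref{nonlinear} and~\ref{linear},
$z(T_N)$ tends to $u_1$ in $L^3$. Finally,
$$
\|u_1\circ X-u_1\|_{L^3}\leq\|\nabla u_1\|_{L^\infty}\|X-\Id\|_{L^3}
\longrightarrow0 .
$$
All these limits are uniform for $u_0$ in $K$. As $X$ preserves volume, we
obtain \eqref{limit}. In particular $M_\alpha(D)$ maps real fields to real
fields, so it is a bounded operator on $\cB_\Lambda$.
\end{proof}

\section{The global wellposedness of (NS3D) for the perturbed initial data}

For a compact subset $K$ of $L^3_\sigma$, let us set
$$
\cO(K)=\bigl\{v\in L^3_\sigma\ /\ K+v\subset\cG\bigr\}.
$$
This set is open, because $\cG$ is open and $K$ is compact. We first prove that
it is not empty when $K$ is a compact subset of $\cB_\Lambda$. Then we prove
that it contains elements of the required size.

\begin{lem}\label{onestep}
Let $K$ be a compact subset of $\cB_\Lambda$ and let $M=M_{\alpha,e,k}$. If
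$\cO(M(D)K)$ is not empty, then $\cO(K)$ is not empty.
\end{lem}

\begin{proof}
The union of the spaces $\cB_{\Lambda'}$ is dense in $L^3_\sigma$. As $M(\xi)$
is invertible almost everywhere, $M(D)\cB_{\Lambda'}$ is dense in
$\cB_{\Lambda'}$. Indeed, we may invert $M$ on the set where
$|\det M|\geq\delta$ and let $\delta$ tend to $0$. So we can find
$\Lambda'\geq\Lambda$ and $v'$ in $\cB_{\Lambda'}$ such that $M(D)v'$ belongs to
the open set $\cO(M(D)K)$. The set $K'=K+v'$ is compact in $\cB_{\Lambda'}$, and
$M(D)K'\subset\cG$.

We apply Theorem~\ref{eddy} to $K'$. For each datum in $K'$, the system
${\rm (NS)}_{W_N}$ has a solution in $L^5([0,T_N]\times\R^3)$. Its value at time
$T_N$ approaches the compact subset $M(D)K'$ of $\cG$, uniformly with respect to
the datum. Moreover,
$$
\|W_N(T_N+\cdot)\|_Z\leq\frac\alpha N\,\cdotp
$$
By Lemma~\ref{stability} with $V=0$ and $V_N=W_N(T_N+\cdot)$, the solution
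extends to an element of $Y$ when $N$ is large. Thus $K'\subset\cG_{W_N}$ for
some $N$. By Corollary~\ref{twouses} (ii), there is $v''$ such that
$K+v'+v''\subset\cG$.
\end{proof}

\begin{lem}\label{nonempty}
If $K$ is a compact subset of $\cB_\Lambda$, then $\cO(K)$ is not empty.
\end{lem}

\begin{proof}
Let $P_\alpha(\xi)$ be the product, in any order, of the six maps
$M_{\alpha,e_i,e_j}(\xi)$ with $i\neq j$. For a divergence free field $a$, we
set $Qa=\sum_j\partial_j^2a^je_j$. Then
$$
\sum_{i\neq j}\partial_i^2a=2\Delta a,\qquad
\sum_{i\neq j}\partial_i^2a^je_j=\Delta a-Qa,\qquad
\sum_{i\neq j}\partial_i\partial_ja^je_i=-Qa .
$$
Hence \eqref{expansion} gives
$$
P_\alpha(D)=\Id+\frac34\,\alpha^2\,\PP Q+O(\alpha^3).
$$
On $\xi^\perp$, the symbol of $\PP Q$ is hermitian, and its quadratic form is
$-\sum_j\xi_j^2|a^j|^2$. For $\alpha$ small and $|\xi|\leq\Lambda$, it follows
that
$$
|P_\alpha(\xi)|\leq1-\frac34\,\alpha^2\min_j\xi_j^2+C\alpha^3 .
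$$
We take $\alpha=n^{-\frac13}$. By the inequalities of Hausdorff-Young and
H\"older,
$$
\|P_\alpha(D)^nu_0\|_{L^3}\leq
C\Bigl\|\exp\Bigl(-\frac34\,n^{\frac13}\min_j\xi_j^2\Bigr)
\Bigr\|_{L^6(|\xi|\leq\Lambda)}\|u_0\|_{L^2}.
$$
The right-hand side tends to $0$ as $n$ tends to infinity, uniformly on $K$. So,
for $n$ large, $P_\alpha(D)^nK$ is contained in $\cG$. This means that
$\cO(P_\alpha(D)^nK)$ contains $0$. We conclude by applying Lemma~\ref{onestep}
$6n$ times.
\end{proof}

The next lemma adapts the repeated squaring of \cite{palasek}.

\begin{lem}\label{size}
There is a universal constant $C_1$ with the following property. Let $K$ be a
compact subset of $L^3_\sigma$ such that $\cO(K)$ is not empty, and let
$\eta>0$. Then $\cO(K)$ contains a field $v$ with
$$
\|v\|_{{\rm BMO}^{-1}}\leq C_1\quad\hbox{and}\quad
\|v\|_{\dot B^{-1}_{\infty,\infty}}\leq\eta .
$$
\end{lem}

\begin{proof}
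We write $\cO=\cO(K)$. Let $\cR_A$ be the set of fields $\PP\dive R$, where $R$
is a symmetric matrix with entries in $C_c^\infty$ and $\|R\|_{L^\infty}\leq A$.
The union of the sets $\cR_A$ is dense in $L^3_\sigma$. Indeed, a divergence
free field whose Fourier transform is in $C_c^\infty(\R^3\setminus\{0\})$ can be
written $\Delta\psi=\dive(\nabla\psi+(\nabla\psi)^T)$, where $\psi$ is a
divergence free Schwartz field, and we may truncate this matrix. So $\cO$ meets
some $\cR_A$.

Let $\PP\dive R$ belong to $\cO\cap\cR_A$. We fix six unit vectors $\nu_i$ such
that the matrices $\nu_i\otimes\nu_i$ form a basis of the symmetric matrices,
and we write $-4R=\sum_i\rho_i\,\nu_i\otimes\nu_i$. Let $\gamma$ be a cut-off
function with values in $[0,1]$ which equals $1$ on the support of $R$. Let
$A'=CA$ be larger than all the $\|\rho_i\|_{L^\infty}$. Then $\rho_i$ is the
difference of the squares of the smooth functions $\gamma\sqrt{A'+\rho_i}$ and
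$\gamma\sqrt{A'}$. If $(\nu,\nu',\nu'')$ is an orthonormal basis, we have
$$
-\chi^2\nu\otimes\nu=\chi^2\nu'\otimes\nu'+\chi^2\nu''\otimes\nu''-\chi^2\Id,
$$
and $\PP\dive$ annihilates the last term. Therefore $\cO$ contains a field of
the form
\begin{equation}\label{sumstress}
-\sum_{j=1}^{18}r_j\quad\hbox{with}\quad
r_j=\frac14\,\PP\dive(\chi_j^2\,\tau_j\otimes\tau_j),\qquad
|\tau_j|=1,\qquad\|\chi_j\|_{L^\infty}\leq C\sqrt A .
\end{equation}
As $\cO$ is open, we may replace the $\chi_j$ by nearby Schwartz functions with
compactly supported Fourier transforms.

By Corollary~\ref{twouses} (i), if $v$ belongs to $\cO$, then so does
$v+r+\phi_\lambda$ for $\lambda$ large. We apply this successively to the
$r_j$, with $e=\tau_j$ and any unit vector $k$ orthogonal to $\tau_j$. We find
that $\cO$ contains a sum of $18$ wave packets of the form \eqref{packet}. This
sum is $\PP\dive R'$, where $R'$ is a symmetric Schwartz matrix bounded by
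$C\sqrt A$. After truncating $R'$, we see that $\cO$ meets $\cR_{C_0\sqrt A}$,
where $C_0$ is universal. Repeating this finitely many times, we conclude that
$\cO$ meets $\cR_A$ with $A=2C_0^2$.

We now use \eqref{sumstress} once more, with this value of $A$. We split each
$r_j$ into $n$ equal parts, which correspond to the function $\chi_j/\sqrt n$.
The same argument shows that $\cO$ contains a sum $v$ of $18n$ wave packets. We
choose their frequencies successively so large that each dyadic block meets at
most one packet. Each packet meets a bounded number of blocks, and it is the
image under $\PP\dive$ of a matrix bounded by $C/\sqrt n$. Hence
$$
\|v\|_{\dot B^{-1}_{\infty,\infty}}\leq\frac C{\sqrt n}\quad\hbox{and}\quad
\|v\|_{{\rm BMO}^{-1}}\leq C\|v\|_{\dot B^{-1}_{\infty,2}}\leq C_1 .
$$
It suffices to take $n$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma~\ref{nonempty}, the set $\cO(u_\star+K)=\cO(K)-u_\star$ is not empty.
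By Lemma~\ref{size}, it contains a field whose norm is at most $C_1$ in
${\rm BMO}^{-1}$ and at most $\eta/2$ in $\dot B^{-1}_{\infty,\infty}$. This set
is open in $L^3_\sigma$, in which the divergence free fields of $C_c^\infty$ are
dense. Since $L^3$ is continuously embedded in ${\rm BMO}^{-1}$ and in
$\dot B^{-1}_{\infty,\infty}$, the theorem follows with $C_\star=C_1+1$.
\end{proof}

\end{document}
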